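\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\def\CC{\mathbb{C}}
\def\CCI{\hat{\mathbb{C}}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\DD{\overline{\mathbb{D}}}
\def\G{\Gamma}
\def\g{\gamma}
\def\e{\epsilon}
\def\Ratp{\mathrm{Rat}_{+}}
\def\Aut{\mathrm{Aut}}
\def\Rot{\mathrm{Rot}}
\def\Mc{\mathfrak{M}_{1,c}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}
\title{The cooperation principle for generic random rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
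Sumi proved that for an open and dense set of i.i.d.\ random polynomial systems, the averaged system has no chaos. We prove this for random rational maps of the Riemann sphere $\CCI$. An open and dense set of systems splits into three open classes. The first consists of the mean stable systems. In the other two the Julia set is $\CCI$, and yet the distribution of the random orbit converges to a unique stationary measure, uniformly in the initial point. In the second class the Lyapunov exponent is negative. In the third it is positive and the stationary measure is absolutely continuous. All three classes occur for quadratic rational maps. The result covers finitely generated systems, with no arithmetic condition on the generators. The main new tool is a smoothing estimate for the transition operator, derived from the distribution of high order jets of random compositions.
\end{abstract}

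\section{Introduction}

We study the independent and identically distributed random iteration of rational maps of $\CCI$. A single map of degree at least two is chaotic on its Julia set. If the map is drawn at random at each step, one may ask whether the chaos survives in the averaged system, that is, in the evolution of probability distributions. Fornaess and Sibony \cite{FS} considered small random perturbations of one map. Sumi \cite{S11,S13} developed a general theory by means of rational semigroups. He found that for generic random polynomials the chaos disappears, and he called this the cooperation principle. Our purpose is to prove this principle for generic random rational maps.

We use the notation of \cite{S13}; details are in Section~\ref{Pre}. Let $\Ratp$ be the space of rational maps of degree at least two, and $\mathcal P$ the subspace of polynomials. For $\mathcal Y\subset\Ratp$, let $\Mc(\mathcal Y)$ be the space of compactly supported Borel probability measures on $\mathcal Y$. It carries the topology $\mathcal O$ of weak convergence together with Hausdorff convergence of supports. The support of $\tau\in\Mc(\mathcal Y)$ generates a semigroup $G_\tau$, with Julia set $J(G_\tau)$. The transition operator is $M_\tau\varphi(z)=\int\varphi(f(z))\,d\tau(f)$.

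We say that $\tau$ satisfies the {\bf cooperation principle} if the following two conditions hold.
\begin{itemize}
\item The iterates of the dual operator $M_\tau^*$ are equicontinuous on the space of probability measures on $\CCI$. In the notation of \cite{S13}, $J_{meas}(\tau)=\emptyset$.
\item $C(\CCI)=U_\tau\oplus\{\varphi\mid M_\tau^n\varphi\to0\}$, where $U_\tau$ is spanned by finitely many eigenvectors of $M_\tau$ with eigenvalues of modulus one.
\end{itemize}
We say that $\tau$ is {\bf minimal} if every $G_\tau$-orbit is dense in $\CCI$. Roughly speaking, $\tau$ is {\bf mean stable} if all minimal sets of $G_\tau$ are attracting (see Definition~\ref{d:ms}). The following is known.

\begin{thm}[Sumi, {\cite[Theorems 1.1, 1.2, 1.5--1.7]{S13}}]\label{t:sumi}\
\begin{itemize}
\item[{\rm(1)}] The mean stable elements of $\Mc(\Ratp)$ form an open set, and they satisfy the cooperation principle.
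\item[{\rm(2)}] The mean stable elements are dense in $\Mc(\mathcal P)$.
\item[{\rm(3)}] The elements which are either mean stable, or minimal with $J(G_\tau)=\CCI$, are dense in $\Mc(\Ratp)$.
\end{itemize}
\end{thm}

Sumi and Watanabe \cite{SW} extended Theorem~\ref{t:sumi} to Markovian noise. There are related results for holomorphic families with common fixed points \cite{S21}, for polynomial automorphisms of $\CC^2$ \cite{S24}, and for random systems with complete connections \cite{E}. The mechanism in this theory is that random orbits enter the Fatou set. It is not available in the second alternative of (3), where the Fatou set is empty. Sumi and Watanabe compare (3) with Lyubich's theorem that almost every real quadratic map is regular or stochastic \cite{Ly}, and they point out that they do not obtain an absolutely continuous invariant measure in the second alternative.

Our main result describes this alternative on an open and dense set. We denote by $m$ the normalized spherical area. If $\tau$ has a unique stationary measure, we denote it by $\mu_\tau$ and its Lyapunov exponent by $\chi(\tau)$.

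\begin{thm}[Cooperation principle for rational maps, see Theorem~\ref{t:main}]\label{t:intro}
Let $p\ge1$. There is an open and dense subset of $(\Mc(\Ratp),\mathcal O)$ on which the cooperation principle holds. It is the disjoint union of three open sets, on which respectively the following hold.
\begin{itemize}
\item[{\rm(I)}] $\tau$ is mean stable.
\item[{\rm(II)}] $\tau$ is minimal, $J(G_\tau)=\CCI$, the stationary measure is unique, and $\chi(\tau)<0$. For Lipschitz $\varphi$, the functions $M_\tau^n\varphi$ converge to $\int\varphi\,d\mu_\tau$ uniformly and exponentially fast.
\item[{\rm(III)}] $\tau$ is minimal, $J(G_\tau)=\CCI$, the stationary measure is unique, $\chi(\tau)>0$, and $\mu_\tau\ll m$. For Lipschitz $\varphi$, we have $\|M_\tau^n\varphi-\int\varphi\,d\mu_\tau\|_\infty=O(n^{-p})$.
\end{itemize}
The same holds in the space of rational maps of any fixed degree at least two.
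\end{thm}

Classes (II) and (III) are non-empty (Example~\ref{ex:quad}). Thus Theorem~\ref{t:sumi}(2) is false for rational maps, while its consequence, the generic cooperation principle, remains true. In class (III) almost every sequence of maps has Julia set $\CCI$, so the chaos disappears only after averaging.

\begin{rem}
The difficulty in Theorem~\ref{t:intro} is openness. For smooth noise, convergence follows from Doeblin's classical argument. But every open set of measures contains finitely supported ones, whose transition probabilities are atomic at all times. Closeness to a smooth noise is not enough in general. For instance, on $\mathbb R/\mathbb Z$ the uniform measures on $\{x\mapsto2x+j/k\mid 0\le j<k\}$ tend to a smooth noise as $k\to\infty$, and each of them has a finite invariant set.
\end{rem}

Outside complex dynamics, the closest results we know concern diffeomorphisms. Brown and Rodriguez Hertz \cite{BRH} classified hyperbolic stationary measures on surfaces. B\'enard and Zhang \cite{BZ} proved equidistribution of infinite orbits for open sets of random walks close to volume preserving ones, under a gap condition on the Lyapunov spectrum. Our maps are conformal and non-invertible, they have critical points, and they need not nearly preserve area. Non-invertibility is a real obstacle: Goverse and Kleptsyn \cite{GK} constructed smooth random circle coverings with an atomic stationary measure and no common invariant measure.

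We outline the proof in class (III). The dynamics contracts the normalized jets of order $Q$. From this we deduce that, for every $\tau$ near a smooth noise, the law of the jet of a long composition is dominated by Lebesgue measure, up to a loss whose exponential rate does not depend on $Q$. On a small disc the composition therefore behaves like a random polynomial of degree $Q$. Such a polynomial averages out any given oscillating function, except with a probability whose exponential rate grows linearly in $Q$. For large $Q$ the gain exceeds the loss. This gives the smoothing estimate, Proposition~\ref{p:smooth}. An induction on scales then controls the returns to critical points.

Several ingredients are adapted from elsewhere. Class (II) is treated by the method of Le Page \cite{LP}; see \cite{BM} for a general theory. Persistence of minimality uses a covering family of contractions, as in \cite{HN}. Our inverse branches are a form of hyperbolic times \cite{ABV}, and the inductive control of critical returns is in the spirit of \cite{BC}. Lemma~\ref{l:poly} combines the moment method for variables with limited independence (see \cite{BR}) with the selection of separated pieces due to Bourgain and Guth \cite{BG}.

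Section~\ref{Pre} contains definitions, and Section~\ref{Results} the precise statements. Section~\ref{Tools} collects tools, Section~\ref{Proofs} contains the proofs, and Section~\ref{Examples} gives examples.

\section{Preliminaries}\label{Pre}

We give $\CCI$ the metric $|dz|/(1+|z|^2)$, with distance $d$ and open balls $B(z,r)$. Euclidean discs are written $D(z,r)$, and $\DD$ is the closed unit disc. The norm of the derivative of $f$ at $z$ in the spherical metric is $f^\#(z)$. We write $\Aut$ for the M\"obius group and $\Rot$ for its subgroup of rotations. For a real function, $\osc\varphi=\sup\varphi-\inf\varphi$. The $\alpha$-H\"older seminorm is $[\varphi]_\alpha$, and $\|\varphi\|_\alpha=\|\varphi\|_\infty+[\varphi]_\alpha$. In the proofs it suffices to consider real test functions.

Let $\tau\in\Mc(\Ratp)$, with support $\G_\tau$. The Fatou set $F(G_\tau)$ is the largest open set on which $G_\tau$ is equicontinuous, and $J(G_\tau)$ is its complement. The former is forward invariant and the latter backward invariant.

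Let $\g=(\g_1,\g_2,\dots)$ be independent maps with law $\tau$. We put $\g_{n,1}=\g_n\circ\dots\circ\g_1$ and $z_n=\g_{n,1}(z_0)$. The law of $\g_{n,1}$ is $\tau^{(n)}$. We write $\PP_z,\EE_z$ when $z_0=z$, and $\PP_m$ when $z_0$ has law $m$ and is independent of $\g$. The set $J_\g$ consists of the points near which $\{\g_{n,1}\}_n$ is not equicontinuous. A probability measure $\mu$ is stationary if $M_\tau^*\mu=\mu$. Such measures exist, and each of them satisfies
\begin{equation}\label{e:osc}
\Big\|M_\tau^n\varphi-\int\varphi\,d\mu\Big\|_\infty\le\osc M_\tau^n\varphi .
\end{equation}
We put $\Lambda_\tau(z)=\int\log f^\#(z)\,d\tau(f)$. If the stationary measure is unique, then $\chi(\tau)=\int\Lambda_\tau\,d\mu_\tau\in[-\infty,\infty)$.

\begin{df}[\cite{S13}]\label{d:ms}
The measure $\tau$ is mean stable if there are $n\in\NN$ and non-empty open sets $V,U$ with $\overline V\subset U$ and $\overline U\subset F(G_\tau)$, such that every composition of $n$ elements of $\G_\tau$ maps $\overline U$ into $V$, and every $G_\tau$-orbit meets $U$.
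\end{df}

Besides Theorem~\ref{t:sumi}(1), we use the following result. Its alternatives correspond to the presence and the absence of an attracting minimal set.

\begin{thm}[{\cite[Theorems 3.19 and 3.21]{S13}}]\label{t:alt}
Let $\mathcal Y'$ be a closed subset of $\Ratp$. Suppose that for each $(z,f)\in\CCI\times\mathcal Y'$ there is a holomorphic family in $\mathcal Y'$ through $f$ along which the image of $z$ is non-constant in every neighborhood of $f$. Let $\tau\in\Mc(\mathcal Y')$. Then either $\tau$ is a limit of mean stable elements of $\Mc(\mathcal Y')$, or every compact neighborhood of $\G_\tau$ in $\mathcal Y'$ generates a semigroup all of whose orbits are dense.
\end{thm}

\begin{df}
A measure $\tau$ is {\bf smooth} if it is a finite convex combination, with positive weights, of laws of maps $A\circ f\circ B$. Here $f\in\Ratp$ is fixed, and $A,B$ are independent with compactly supported $C^\infty$ densities on $\Aut$. We then let $\G^\circ$ be the set of these maps $A\circ f\circ B$ at which both densities are positive, and $G^\circ$ the semigroup it generates.
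\end{df}

The semigroup $G^\circ$ is dense in $G_\tau$. If $g$ belongs to $\G^\circ$ or $G^\circ$, then so does $A\circ g\circ B$ for all $A,B\in\Aut$ near the identity.

\section{Results}\label{Results}

A set $\mathcal Y\subset\Ratp$ is {\bf M\"obius invariant} if $A\circ f\circ B\in\mathcal Y$ whenever $f\in\mathcal Y$ and $A,B\in\Aut$. Examples are $\Ratp$, the maps of a given degree, and the maps with exactly two critical points.

\begin{thm}[Cooperation principle for rational maps]\label{t:main}
Let $\mathcal Y\subset\Ratp$ be M\"obius invariant and let $p\ge1$. Let $\mathcal V_0$ be the set of mean stable elements of $\Mc(\mathcal Y)$. There are open sets $\mathcal V_-,\mathcal V_+\subset\Mc(\mathcal Y)$ with the following properties.
\begin{itemize}
\item[{\rm(1)}] The union $\mathcal V=\mathcal V_0\cup\mathcal V_-\cup\mathcal V_+$ is disjoint, open and dense. The finitely supported elements of $\mathcal V$ are dense in $\Mc(\mathcal Y)$.
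\item[{\rm(2)}] Every $\tau\in\mathcal V$ satisfies the cooperation principle.
\item[{\rm(3)}] Every $\tau\in\mathcal V_-\cup\mathcal V_+$ is minimal, has $J(G_\tau)=\CCI$, and has a unique stationary measure $\mu_\tau$. This measure has full support and depends continuously on $\tau$.
\item[{\rm(4)}] The conclusions of Theorem~\ref{t:neg} hold on $\mathcal V_-$, and those of Theorem~\ref{t:pos} hold on $\mathcal V_+$, with locally uniform constants.
\end{itemize}
\end{thm}

This follows from three local results. In them, neighborhoods are taken in $(\Mc(\Ratp),\mathcal O)$.

\begin{thm}\label{t:persist}
Let $\tau_0$ be smooth and minimal.
\begin{itemize}
\item[{\rm(1)}] Every $\tau$ in a neighborhood of $\tau_0$ is minimal and has $J(G_\tau)=\CCI$.
\item[{\rm(2)}] The measure $\tau_0$ is a limit of smooth measures with the same support and non-zero Lyapunov exponent.
\end{itemize}
\end{thm}

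\begin{thm}[Negative exponent]\label{t:neg}
Let $\tau_0$ be smooth and minimal with $\chi(\tau_0)<0$. There are $\alpha,\theta\in(0,1)$ and $C>0$ such that every $\tau$ in a neighborhood of $\tau_0$ has a unique stationary measure, $\chi(\tau)<0$, and
\[
\Big\|M_\tau^n\varphi-\int\varphi\,d\mu_\tau\Big\|_\alpha\le C\theta^n\|\varphi\|_\alpha\qquad(n\in\NN).
\]
\end{thm}

\begin{thm}[Positive exponent]\label{t:pos}
Let $\tau_0$ be smooth and minimal with $\chi(\tau_0)>0$, and let $p\ge1$. There is $C>0$ such that every $\tau$ in a neighborhood of $\tau_0$ has a unique stationary measure and
\[
\Big\|M_\tau^n\varphi-\int\varphi\,d\mu_\tau\Big\|_\infty\le Cn^{-p}\Lip\varphi\qquad(n\in\NN).
\]
Moreover $\mu_\tau\ll m$, $\chi(\tau)>0$, and $J_\g=\CCI$ almost surely.
\end{thm}

\begin{rem}
The neighborhood in Theorem~\ref{t:pos} depends on $p$, and we do not know whether the convergence is exponential. Sumi proves Theorem~\ref{t:sumi}(3) for all families $\mathcal Y'$ as in Theorem~\ref{t:alt}. We treat only M\"obius invariant families.
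\end{rem}

\section{Tools}\label{Tools}

We begin with three elementary facts. Let $\mathcal G\subset\Ratp$ be compact, and let $d_*$ be the largest degree in $\mathcal G$.

First, let $X$ be a compact metric space and $u$ a bounded upper semicontinuous function on $X\times\mathcal G^n$. Then $\tau\mapsto\sup_x\int u(x,\cdot)\,d\tau^{\otimes n}$ is upper semicontinuous on the probability measures on $\mathcal G$. Also, as $\tau\to\tau_0$, we have $\|M_\tau^n\varphi-M_{\tau_0}^n\varphi\|_\infty\to0$ uniformly for $\varphi$ in an equicontinuous family. We refer to these facts as {\em semicontinuity}.

Second, for $f\in\mathcal G$ the number $f^\#(z)$ is bounded below by a constant times the product of the distances from $z$ to the $2\deg f-2$ critical points. Hence
\begin{equation}\label{e:sub}
m\{f^\#\le e^{-y}\}\le Ce^{-y/d_*}\qquad(f\in\mathcal G,\ y\ge0).
\end{equation}

Third, for a bounded function $F$ put $S_rF(z)=\sup_{B(z,r)}F$. This function is lower semicontinuous. If $0\le F\le1$, then $F^{[r]}(z)=\sup_w\,(F(w)-d(z,w)/r)$ satisfies
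\begin{equation}\label{e:maj}
F\le F^{[r]}\le S_rF,\qquad \Lip F^{[r]}\le1/r .
\end{equation}

\subsection{Smooth measures}

\begin{lem}\label{l:smooth}
Let $\tau_0$ be smooth and minimal.
\begin{itemize}
\item[{\rm(1)}] $G^\circ(z)=\CCI$ for every $z$.
\item[{\rm(2)}] $M_{\tau_0}$ has a $C^\infty$ kernel with respect to $m$, and $\osc M_{\tau_0}^n\varphi\le C\theta^n\osc\varphi$ for some $\theta<1$. The stationary measure is unique and has a positive $C^\infty$ density $h_0$.
\item[{\rm(3)}] $\Lambda_{\tau_0}$ is $C^\infty$. Uniformly in $z$, the variable $|\log\g_1^\#(z)|$ has an exponential tail, and $\EE|\log\g_{n,1}^\#(z)-n\chi(\tau_0)|=O(\sqrt n)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Fix $w\in\CCI$ and $g\in G^\circ$. The preimages of $w$ under the maps $g\circ B$, with $B$ near the identity, fill a set with non-empty interior. This set meets the dense set $G^\circ(z)$.

(2) Since $A\mapsto A(z)$ is a submersion, $M_{\tau_0}^n$ has a smooth kernel $k_n$. We have $k_n(z,g(z))>0$ if $g$ is a composition of $n$ elements of $\G^\circ$. Let $w$ be a fixed point of an element of $\G^\circ$. The open sets $\{k_n(\cdot,w)>0\}$ increase with $n$ and cover $\CCI$ by (1). The same is true of the sets $\{k_n(w,\cdot)>0\}$. So $k_n>0$ everywhere for large $n$, and Doeblin's argument gives the claims.

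(3) The point $B(z)$ has a density which is smooth in both variables. The chain rule and \eqref{e:sub} give the smoothness of $\Lambda_{\tau_0}$ and the tail estimate. The variables $\zeta_s=\log\g_s^\#(z_{s-1})-\chi(\tau_0)$ are therefore bounded in $L^2$. By (2), $|\EE(\zeta_{s+j}\mid\g_1,\dots,\g_s)|\le C\theta^j$ for $j\ge1$. Hence $\EE(\zeta_1+\dots+\zeta_n)^2=O(n)$.
\end{proof}

\subsection{Jets}

Fix an integer $Q\ge3$. For $a=(a_2,\dots,a_Q)\in\CC^{Q-1}$ put $P_a(u)=u+\sum_{i=2}^Qa_iu^i$. Let $\mathcal J=\Rot\times\CC^{Q-1}$, and let $\vol$ be the product of the Haar probability measure and Lebesgue measure. We identify $\Psi=(U,a)\in\mathcal J$ with the map $U\circ P_a$.

A holomorphic germ $(\CC,0)\to\CCI$ whose derivative at $0$ has norm one agrees to order $Q$ with exactly one element of $\mathcal J$. If $z=\Psi(0)$ is not critical for $f$, we let $\hat f\Psi\in\mathcal J$ be the element determined by the germ $u\mapsto f(\Psi(u/f^\#(z)))$. Then $\widehat{g\circ f}=\hat g\circ\hat f$.

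\begin{lem}\label{l:transfer}
The image of $h\cdot\vol$ under $\hat f$ has density
\[
\mathcal L_fh(\Psi')=\sum_{\hat f\Psi=\Psi'}f^\#(\Psi(0))^{Q^2-Q-2}\,h(\Psi).
\]
We have $\|\mathcal L_fh\|_\infty\le(\sup f^\#)^{Q^2}\|h\|_\infty$. If $h$ is bounded and continuous, then $\mathcal L_fh(\Psi')$ is continuous in $(f,\Psi')$.
\end{lem}

\begin{proof}
Write $\hat f(U,a)=(U',a')$ and $b=f^\#(U(0))$. The map $U\mapsto U'$ is the map induced by $f$ on the unit tangent bundle. It rotates the fibers, so its Jacobian is $b^2$. For fixed $U$, the coefficient $a_i'$ is $b^{1-i}a_i$ plus a polynomial in $a_2,\dots,a_{i-1}$. So $a\mapsto a'$ is a bijection with real Jacobian $b^{-Q(Q-1)}$. This proves the formula, in which there is one term for each non-critical preimage of $\Psi'(0)$. The bound follows from $\deg f\le(\sup f^\#)^2$. Continuity holds because terms near critical points are small.
\end{proof}

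We put $\mathcal L_\tau=\int\mathcal L_f\,d\tau(f)$.

\begin{lem}\label{l:jets}
Let $\tau_0$ be smooth, $L\ge Q$, $\mathcal K\subset\mathcal J$ compact, and $\e>0$. There is $\e'>0$ such that $\tau_0^{(L)}\{g\mid\hat g\Psi\in E\}\le\e$ for every $\Psi\in\mathcal K$ and every Borel set $E$ with $\vol E\le\e'$.
\end{lem}

\begin{proof}
It suffices to treat the law of $g_A=A_L\circ f_L\circ A_{L-1}\circ\dots\circ f_1\circ A_0$. Here the $f_s\in\Ratp$ are fixed, and $A\in\Aut^{L+1}$ has a bounded density.

Put $w_s=f_s\circ\dots\circ f_1$ and $w_0=\mathrm{id}$. Choose a holomorphic vector field $X$ on $\CCI$ which does not vanish at any critical value of any $w_s$. The polar divisor of the meromorphic vector field $X_s=w_s^*X$ is the critical divisor of $w_s$. These divisors increase strictly with $s$, so $X_0,\dots,X_Q$ are linearly independent. Hence their Wronskian is non-zero at some point $x$ which is not critical for $w_L$.

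Moving $A_s$ from the identity along the flow of $X$ changes $g_A$, to first order, by $Dw_L\cdot X_s$. Therefore the map which sends $A$ to the $Q$-jet of $g_A$ at $x$ is a submersion at $(\mathrm{id},\dots,\mathrm{id})$. For any other point $z$ we get a point of submersion by taking $A_0(z)=x$. These maps are holomorphic and $\Aut^{L+1}$ is connected. Normalization is a submersion from the invertible jets onto $\mathcal J$. So for every $\Psi$, the map $A\mapsto\hat g_A\Psi$ is defined and submersive outside a proper analytic subset.

Given $\Psi_0$, take a compact set of parameters of probability at least $1-\e/2$ on which this map is a submersion. For $\Psi$ near $\Psi_0$, the images of this part of the law have uniformly bounded densities. The lemma follows by compactness of $\mathcal K$.
\end{proof}

\subsection{Random polynomials}

Let $q\in\NN$. Let $\xi=(\xi_2,\dots,\xi_{2q+1})$ be a random vector with a fixed $C^\infty$ density, compactly supported in the unit polydisc.

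\begin{lem}\label{l:poly}
There is $C=C(q)$ such that the following holds for all sufficiently small $r>0$ and all $K\in[1,r^{-1/10}]$. Assume that:
\begin{itemize}
\item $\psi:\CC\to[-1,1]$ is continuous, and $\psi=(1+|z|^2)^2\Delta\Theta$ in the sense of distributions, where $\Theta$ is continuous and $|\Theta|\le r$;
\item $\nu$ is a signed measure on $\DD$ of total variation at most $1$, and $|\nu|(D(u,s))\le Ks^2$ for all $u$ and all $s\ge r^{1/8}$;
\item $P:\DD\to\DD$ is continuous, and $P^\xi(u)=P(u)+r^{1/4}\sum_{i=2}^{2q+1}\xi_iu^i$.
\end{itemize}
Then
\[
\PP\Big(\Big|\int\psi\circ P^\xi\,d\nu\Big|\ge\frac1K\Big)\le CK^Cr^{q/4}.
\]
\end{lem}

\begin{proof}
Put $\vartheta=1/(10qK)\ge r^{1/8}$, and partition $\CC$ into the squares of the grid $\vartheta\mathbb Z^2$. At most $5\vartheta^{-2}$ squares meet $\DD$, and each has $|\nu|$-mass at most $1/(100q^2K)$. Put $I_S=\int_S\psi\circ P^\xi\,d\nu$.

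If the total integral has modulus at least $1/K$, then the squares with $|I_S|\ge\vartheta^2/(10K)$ contribute at least $1/(2K)$. So there are at least $50q^2$ of them. Among these we can choose $q$ squares at distance at least $\vartheta$ from each other and from $0$. By a union bound and Markov's inequality, it suffices to prove
\begin{equation}\label{e:moment}
\EE\prod_{j=1}^qI_{S_j}^2\le CK^Cr^{q/4}
\end{equation}
for any fixed squares $S_1,\dots,S_q$ separated in this way.

Fix $u_j,u_j'\in S_j$, and put $J=\{j\mid|u_j-u_j'|\ge r^{1/8}\}$. For $j\in J$, Lagrange interpolation gives a polynomial $\pi_j$ in the span of $u^2,\dots,u^{2q+1}$ which equals $1$ at $u_j$ and vanishes at the other $2q-1$ points. Its coefficients are bounded by $CK^Cr^{-1/8}$.

The substitution $P^\xi\mapsto P^\xi+w\pi_j$ is a translation of $\xi$. It adds $w$ to $P^\xi(u_j)$ and leaves the other $2q-1$ values unchanged. The Laplacian in $w$ defines a second order operator $\Delta_j$ in $\xi$, with constant coefficients bounded by $CK^Cr^{-3/4}$. For each $j\in J$ write
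\[
\psi(P^\xi(u_j))=(1+|P^\xi(u_j)|^2)^2\,\Delta_j\big[\Theta(P^\xi(u_j))\big]
\]
and integrate by parts. The operators $\Delta_j$ then act only on the density of $\xi$ and on the factors $(1+|P^\xi(u_j)|^2)^2$, whose derivatives in $\xi$ are bounded. Thus
\[
\Big|\EE\prod_{j=1}^q\psi(P^\xi(u_j))\,\psi(P^\xi(u_j'))\Big|\le(CK^Cr^{1/4})^{|J|}.
\]
The configurations with a given $J$ have $|\nu|^{\otimes2q}$-mass at most $(Kr^{1/4})^{q-|J|}$. Integrating and summing over $J$ gives \eqref{e:moment}.
\end{proof}

\section{Proofs}\label{Proofs}

\subsection{Proof of Theorem~\ref{t:persist}}

Choose $f\in\G^\circ$ and a critical point $c$ of $f$. By Lemma~\ref{l:smooth}(1) there is $g\in G^\circ$ with $g(f(c))=c$.

\smallskip\noindent{\bf Statement (1).}
Take a M\"obius coordinate with $c=0$, and put $h=g\circ f$. For small $R>0$ we have $|h'|\le1/4$ on $D(0,4R)$, and $h+a\in G^\circ$ for $|a|\le R$. Put $D=D(0,R)$. Finitely many of the open sets $h(D)+a$ cover $\overline D$. So for $\tau$ near $\tau_0$ there are $h_1,\dots,h_k\in G_\tau$ which map $D(0,3R)$ into itself with Lipschitz constant $1/2$, and which satisfy $\overline D\subset\bigcup_ih_i(D)$. Iterating this inclusion shows that a closed set which meets $D(0,3R)$ and is invariant under the $h_i$ contains $D$.

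By Lemma~\ref{l:smooth}(1), $\CCI$ is covered by finitely many preimages of $D$ under elements of $G^\circ$, and also by finitely many images. Both coverings persist under small perturbations of the maps. Hence every $\tau$ near $\tau_0$ is minimal.

Next let $0$ be a fixed point of some $g_1\in G^\circ$ with multiplier of modulus greater than $4$, and let $h$ be the local inverse of $g_1$. Then $h+a$ is an inverse branch of $z\mapsto g_1(z-a)$, which belongs to $G^\circ$ for small $a$. The same construction gives contractions $h_i$ which are inverse branches of elements of $G_\tau$. The set $J(G_\tau)$ is invariant under them and contains their fixed points. So it contains a disc. Since $F(G_\tau)$ is forward invariant, minimality forces $F(G_\tau)=\emptyset$.

\smallskip\noindent{\bf Statement (2).}
Let $\sigma$ be smooth with $\G_\sigma\subset\G_{\tau_0}$, and put $\tau_\e=(1-\e)\tau_0+\e\sigma$. We expand $\chi(\tau_\e)$ in powers of $\e$ and show that some coefficient is non-zero for a suitable $\sigma$.

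Write $\mu_0=h_0m$, $P=M_{\tau_0}^*$, $P_\sigma=M_\sigma^*$ and $\Pi\nu=\nu(\CCI)\mu_0$. By Lemma~\ref{l:smooth}(2), $S=\sum_{n\ge1}(P^n-\Pi)$ is a bounded operator on signed measures. It has a smooth kernel, because $S=P+P^2-2\Pi+PSP$. Put $W=(I+S)(P_\sigma-P)$. The stationarity equation gives $\mu_{\tau_\e}=\mu_0+\e W\mu_{\tau_\e}$. Hence, for small $\e\ge 0$,
\[
\chi(\tau_\e)=\chi(\tau_0)+\sum_{k\ge1}b_k(\sigma)\e^k,\qquad
b_k(\sigma)=\int\Lambda_{\tau_0}\,dW^k\mu_0+\int(\Lambda_\sigma-\Lambda_{\tau_0})\,dW^{k-1}\mu_0 .
\]
The operator $W-P_\sigma$ has a smooth kernel for every compactly supported $\sigma$. So
\begin{equation}\label{e:W}
W^j\mu_0=P_\sigma^j(h_0m)+\sum_{i<j}P_\sigma^i(h_{ij}m)
\end{equation}
with smooth real functions $h_{ij}$. Also, $M_\sigma^i\Lambda_\sigma=\EE\log\g_{i+1,1}^\#-\EE\log\g_{i,1}^\#$ almost everywhere, where the maps have law $\sigma$. Since $w\mapsto\log w^\#$ is continuous from $\Ratp$ to $L^1(m)$, the number $b_k(\sigma)$ is defined and continuous for all probability measures $\sigma$ on $\G_{\tau_0}$. A finitely supported measure on $\G^\circ$ is a limit of smooth measures on $\G_{\tau_0}$. So it suffices to find such a measure with $b_k\ne0$ for some $k$.

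Let $A_t$ be a holomorphic family in $\Aut$ with $A_0=\mathrm{id}$, such that $A_t^{-1}(c)$ has non-zero derivative at $t=0$. Consider the list formed by $f$, $f\circ A_t$, and the factors in $\G^\circ$ of $g$. Let $\sigma_t$ be the uniform measure on this list. For a word $w_t$ in the list and small $t\ne0$, the critical points $c_i(t)$ of $w_t$ are locally holomorphic in $t$. Call the word {\em singular} if their derivatives are unbounded as $t\to0$.

The word $(f\circ A_t)\circ g\circ f$ is singular. Indeed, its critical points include the solutions of $g(f(z))=A_t^{-1}(c)$, and $g\circ f$ has local degree at least two at $c$. Let $k$ be the least length of a singular word. Rotate the coordinate so that $\infty$ is not critical at $t=0$ for any word of length at most $k$.

By \eqref{e:W}, up to a smooth function of $t$, the coefficient $b_k(\sigma_t)$ is a finite sum of terms $\int\log w_t^\#\cdot h_{w,t}\,dm$ over words of length at most $k$. The real functions $h_{w,t}(x)$ are smooth in $(t,x)$. For words of length $k$, they are positive constant multiples of $h_0$. The function
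\[
\log w_t^\#(x)-\sum_i\log\frac{|x-c_i(t)|}{\sqrt{1+|x|^2}}
\]
is smooth in $(t,x)$, where critical points are counted with multiplicity. So, up to a smooth function, each term equals $\sum_iu_w(t,c_i(t))$, where
\[
u_w(t,z)=\int\log\frac{|x-z|}{\sqrt{1+|x|^2}}\;h_{w,t}(x)\,dm(x).
\]
The potential $u_w$ is smooth, and $\partial_z\bar\partial_zu_w$ is $h_{w,t}(z)$ times a positive smooth function. For small $t\ne0$,
\[
\partial_t\bar\partial_t\big[u_w(t,c_i(t))\big]=\partial_z\bar\partial_zu_w\cdot|c_i'(t)|^2+O(1+|c_i'(t)|).
\]
Words of length less than $k$ contribute $O(1)$. Let $v(t)$ be the largest of the $|c_i'(t)|$ over words of length $k$. Since $h_0>0$, there is $a>0$ with
\[
\partial_t\bar\partial_t\,b_k(\sigma_t)\ge a\,v(t)^2-C(1+v(t)).
\]
As $v$ is unbounded near $0$, we have $b_k(\sigma_t)\ne0$ for some arbitrarily small $t$. \qed

\subsection{Proof of Theorem~\ref{t:neg}}

By Lemma~\ref{l:smooth}, for large $L$ and $\beta=e^{L\chi(\tau_0)}$ we have
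\[
\osc M_{\tau_0}^L\varphi\le\tfrac12\osc\varphi,\qquad \sup_z\int\log(g^\#(z)+\beta)\,d\tau_0^{(L)}(g)<0 .
\]
The last integrand is bounded. Hence there are $\alpha,\theta_1\in(0,1)$ such that $\int(g^\#(z)+\beta)^\alpha d\tau^{(L)}(g)\le\theta_1$ for all $z$ and all $\tau$ near $\tau_0$. There is $r>0$ such that $d(g(z),g(w))\le(g^\#(z)+\beta)d(z,w)$ for all these maps $g$ whenever $d(z,w)\le r$. Therefore
\[
[M_\tau^L\varphi]_\alpha\le\theta_1[\varphi]_\alpha+r^{-\alpha}\osc\varphi,\qquad
\osc M_\tau^L\varphi\le\tfrac12\osc\varphi+\eta[\varphi]_\alpha .
\]
By semicontinuity, the second inequality holds for any given $\eta>0$ if $\tau$ is close enough to $\tau_0$. Choose $\eta$ with $\theta_1+4r^{-\alpha}\eta<1$. Then $M_\tau^L$ is a strict contraction for the seminorm $[\varphi]_\alpha+4r^{-\alpha}\osc\varphi$. With \eqref{e:osc}, this gives uniqueness and the estimate. Jensen's inequality gives $\alpha L\chi(\tau)\le\log\theta_1<0$. \qed

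\subsection{Proof of Theorem~\ref{t:pos}}

\subsubsection*{Choice of constants}

Let $\mathcal G$ be a compact neighborhood of $\G_{\tau_0}$ in $\Ratp$. Choose $\kappa\in\NN$ with $f^\#\le e^{\kappa\chi(\tau_0)}$ for $f\in\mathcal G$. Put
\[
q=4000\kappa,\qquad Q=100q,\qquad \alpha=10^{-4},\qquad \e=10^{-3}\kappa^{-1}Q^{-2}.
\]
It suffices to prove the conclusions for $\tau^{(L)}$, for one fixed $L$. Indeed, $\osc M_\tau^n\varphi$ is non-increasing in $n$, a stationary measure of $\tau$ is stationary for $\tau^{(L)}$, and its exponent is multiplied by $L$.

We take $L\ge Q$ large and put $\lambda=L\chi(\tau_0)$. We replace $\tau_0$ and $\tau$ by $\tau_0^{(L)}$ and $\tau^{(L)}$, and $\mathcal G$ by its set of $L$-fold compositions. Put
\[
Y_s=|\log\g_s^\#(z_{s-1})-\lambda|\in[0,\infty].
\]
By Lemmas~\ref{l:smooth} and \ref{l:jets} we may now assume the following.
\begin{itemize}
\item[(H1)] $\lambda\ge2$, and $f^\#\le e^{\kappa\lambda}$ for $f\in\mathcal G$.
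\item[(H2)] For $\tau_0$, we have $\EE_zY_1\le\e\lambda$, and $Y_1$ has an exponential tail, uniformly in $z$.
\item[(H3)] The kernel of $M_{\tau_0}$ is bounded by some $C_0$, and $\osc M_{\tau_0}\varphi\le3^{-p-2}\osc\varphi$.
\item[(H4)] The conclusion of Lemma~\ref{l:jets} holds for one step of $\tau_0$.
\end{itemize}

By the inverse function theorem there is $c_0\in(0,1/100]$ with the following property. If $f\in\mathcal G$ and $0<R\le c_0\min\{1,f^\#(z)^2\}$, then $f$ has an inverse branch on $B(f(z),R)$ which sends $f(z)$ to $z$ and has image in $B(z,2R/f^\#(z))$. Put
\[
\mathcal K=\{(U,a)\in\mathcal J\mid|a_i|\le(4/c_0)^i\text{ for }2\le i\le Q\}.
\]

Fix a continuous compactly supported function $h_*\ge1_{\mathcal K}$. By (H4) there is $H\ge1$ such that $\tau_0\{f\mid\hat f\Psi\in E\}\le\e/2$ whenever $\Psi\in\mathcal K$ and $\vol E\le H^{-1}\int h_*\,d\vol$. Choose $\ell\in\NN$ with $(4H)^{1/\ell}\le e^{\lambda/2}$. From now on, $E$ is the compact set
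\[
E=\{\Psi\in\mathcal K\mid\mathcal L_{\tau_0}^\ell h_*(\Psi)\ge H\}.
\]
It satisfies the above bound on the volume, since $\mathcal L_{\tau_0}$ preserves integrals.

Let $d_*$ be the largest degree in $\mathcal G$, and put $A_*=6d_*+1$. Put
\[
\eta=\min\{\e/2,\ 3^{-p-3},\ A_*^{-52}/2\}.
\]
By (H2) there is an integer $T\ge2$ such that, for $\tau_0$,
\begin{equation}\label{e:base}
\sup_z\PP_z\Big(\max_{s\le t^4}Y_s\ge t\Big)\le\eta/4\qquad(t\ge T).
\end{equation}

By semicontinuity and Lemma~\ref{l:transfer}, $\tau_0$ has a weak neighborhood $\Omega$, among probability measures on $\mathcal G$, on which
\begin{gather}
\sup_z\EE_z\min\{Y_1,T\}\le2\e\lambda,\label{e:n1}\\
\mathcal L_\tau^\ell h_*\le2H\quad\text{on }\mathcal K\setminus E,\label{e:n2}\\
\tau\{f\mid f^\#(\Psi(0))\ge1,\ \hat f\Psi\in E\}\le\e\qquad(\Psi\in\mathcal K).\label{e:n3}
\end{gather}
We let $\tau\in\Omega$ and write $M=M_\tau$. {\em Below, the constants $C,c>0$ and the meaning of ``large'' depend only on the choices made so far, and not on $\tau$.}

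For an integer $t\ge T$ we consider the following condition on returns to critical points:
\[
(R_t)\qquad \sup_z\PP_z\Big(\max_{s\le u^4}Y_s\ge u\Big)\le\eta\quad\text{for all integers }u\text{ with }T\le u\le t .
\]
We first derive consequences of $(R_t)$. In Lemma~\ref{l:ind} we use them to prove $(R_t)$ for all $t$, in a smaller neighborhood.

\subsubsection*{Inverse branches and returns to critical points}

Define
\[
V_0=0,\qquad V_s=\max\{V_{s-1}+2Y_s-\lambda/2,\ 0\},\qquad \varrho_s=c_0e^{-V_s}.
\]
Summing the increments of $V$ gives
\begin{equation}\label{e:count}
V_n\le2\sum_{s\le n}Y_s,\qquad \#\{s\le n\mid V_s>0\}\le\frac4\lambda\sum_{s\le n}Y_s .
\end{equation}
Call $\Psi_0=(U,a)\in\mathcal J$ {\em admissible} if $|a_i|\le1$ for all $i$. In this case we take $z_0=\Psi_0(0)$ and put $\Psi_s=\hat\g_{s,1}\Psi_0$, as long as this is defined.

\begin{lem}\label{l:koebe}\
\begin{itemize}
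\item[{\rm(1)}] For all $s,v\ge0$ and all Borel sets $Z$, we have $\PP_m(V_s\le v,\ z_s\in Z)\le Ce^{2v}m(Z)$.
\item[{\rm(2)}] Let $\Psi_0$ be admissible and $V_s<\infty$. Then the coefficients of $\Psi_s$ satisfy $|a_i|\le(4/\varrho_s)^i$. In particular, $\Psi_s\in\mathcal K$ if $V_s=0$. For $|u|\le\varrho_s/8$,
\[
d\Big(\g_{s,1}\circ\Psi_0\big(u/\g_{s,1}^\#(z_0)\big),\ \Psi_s(u)\Big)\le2(4|u|/\varrho_s)^{Q+1}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Suppose $V_s<\infty$, and put $b=\g_s^\#(z_{s-1})\ge e^{\lambda-Y_s}$. Since $\varrho_s\le\varrho_{s-1}e^{\lambda/2-2Y_s}$, we have $\varrho_s\le c_0\min\{1,b^2\}$ and $2\varrho_s/b\le\varrho_{s-1}$. By induction, $\g_{s,1}$ has an inverse branch $B(z_s,\varrho_s)\to B(z_0,c_0)$ which sends $z_s$ to $z_0$.

(1) Fix $\g$ and put $R=c_0e^{-v}$. The density of $z_s$ at $y$, on the event $V_s\le v$, is a sum of terms $\g_{s,1}^\#(x)^{-2}$. Each term corresponds to a different inverse branch on $B(y,R)$. The images of these branches are disjoint. By Koebe's one-quarter theorem, the image containing $x$ has area at least $cR^2\g_{s,1}^\#(x)^{-2}$. So the density is at most $CR^{-2}$.

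(2) The map $\Psi_0$ is univalent on $D(0,1/10)$, and the image of this disc contains $B(z_0,c_0)$. Let $U_s$ be the rotation part of $\Psi_s$. The germ $u\mapsto U_s^{-1}\circ\g_{s,1}\circ\Psi_0(u/\g_{s,1}^\#(z_0))$ has derivative $1$ at $0$, and its inverse extends to a univalent map $D(0,\varrho_s)\to\CC$. By Koebe's theorem, the germ is holomorphic and bounded by $1$ on $D(0,\varrho_s/4)$. Cauchy's estimates give the claims.
\end{proof}

\begin{lem}\label{l:LD}
Assume $(R_t)$. Then $\EE_z\sum_{s\le t}\min\{Y_s,t\}\le3\e\lambda t$ for all $z$. Moreover, for $n\ge6t$,
\[
\PP_z\Big(\sum_{s\le n}Y_s>4\e\lambda n\Big)\le\PP_z\Big(\max_{s\le n}Y_s\ge t\Big)+e^{-cn/t^3}.
\]
\end{lem}

\begin{proof}
Let $T\le u\le t$. By the strong Markov property, the expected number of $s$ with $Y_s\ge u$ among $u^4$ consecutive times is at most $\eta+\eta^2+\dots\le2\eta$. We have $\min\{Y_s,t\}\le\min\{Y_s,T\}+\sum_{u=T}^{t-1}1_{\{Y_s\ge u\}}$. With \eqref{e:n1}, the expectation in the lemma is at most
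\[
2\e\lambda t+2\eta\sum_{u=T}^{t-1}(1+t/u^4)\le2\e\lambda t+4\eta t\le3\e\lambda t .
\]
The second claim follows from Azuma's inequality, applied to the sums of $\min\{Y_s,t\}$ over $\lceil n/t\rceil$ blocks of length $t$. These sums lie in $[0,t^2]$.
\end{proof}

\begin{lem}\label{l:leb}
If $t$ is large and $(R_t)$ holds, then $\PP_m(\max_{s\le t^{11}}V_s\ge t)\le1/t$.
\end{lem}

\begin{proof}
Let $\sqrt t\le v\le t$. We make two observations.

(a) For each $s$, we have $\PP_m(V_{s-1}\le v,\ V_s>A_*v)\le Ce^{-v}$. Indeed, on this event $Y_s>3d_*v$. By (H1), for large $t$ this means $\g_s^\#(z_{s-1})<e^{\lambda-3d_*v}$. Now apply \eqref{e:sub} and Lemma~\ref{l:koebe}(1).

(b) If $V\le v$ at a stopping time, then with conditional probability at least $1-2\eta$ the process $V$ reaches $0$ before it exceeds $2v$. To see this, put $n=\lceil4v/\lambda\rceil$ and apply Lemma~\ref{l:LD} with $\lceil n^{1/4}\rceil$ in place of $t$. With probability at least $1-2\eta$, the next $n$ values of $2Y_s$ have sum at most $8\e\lambda n\le v$. Then $V\le2v$ during these steps, and $V$ reaches $0$ because $\lambda n/2\ge2v$.

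Put $v_i=A_*^i\sqrt t$, and let $I$ be the largest integer with $v_{2I}<t$. By (a), outside an event of probability $Ct^{12}e^{-\sqrt t}$, no step up to time $t^{11}$ leads from $[0,v_{2i}]$ to a value above $v_{2i+1}$, for any $i\le I$.

Fix $s_0<t^{11}$. Let $\mathcal A_i$ be the event that $V_{s_0}=0$, that $V$ exceeds $v_{2i}$ before its next zero, and that for each $j\le i$ its first value above $v_{2j}$ after time $s_0$ is at most $v_{2j+1}$. By (b), $\PP_m(\mathcal A_{i+1})\le2\eta\,\PP_m(\mathcal A_i)$ for $i<I$. Since $I\ge\log t/(4\log A_*)-1$, we get $\PP_m(\mathcal A_I)\le(2\eta)^I\le Ct^{-13}$.

If $V$ reaches $t$ by time $t^{11}$, then either the exceptional event occurs or $\mathcal A_I$ occurs for some $s_0$. The total probability is at most $Ct^{12}e^{-\sqrt t}+Ct^{-2}\le1/t$.
\end{proof}

\subsubsection*{The distribution of jets}

Let $\Psi_0$ be admissible. We say that the path is {\em $n$-regular} if $\sum_{s\le n}Y_s\le4\e\lambda n$, and at most $2\e n$ times $s\in[1,n]$ satisfy $V_{s-1}=V_s=0$ and $\Psi_s\in E$.

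If $V_{s-1}=V_s=0$, then $\Psi_{s-1}\in\mathcal K$ and $\g_s^\#(z_{s-1})\ge1$. So \eqref{e:n3}, Azuma's inequality and Lemma~\ref{l:LD} show that, under $(R_t)$ and for $n\ge6t$,
\begin{equation}\label{e:irreg}
\PP(\text{the path is not $n$-regular})\le\PP_{z_0}\Big(\max_{s\le n}Y_s\ge t\Big)+2e^{-cn/t^3}.
\end{equation}

\begin{lem}\label{l:density}
Let $\Psi_0$ be a random admissible jet, independent of $\g$, with density at most $H_0$. For large $n$ and every Borel set $\mathcal E\subset\mathcal J$,
\[
\PP(\text{\rm the path is $n$-regular and }\Psi_n\in\mathcal E)\le H_0e^{\lambda n}\vol\mathcal E .
\]
\end{lem}

\begin{proof}
Call $s\in[0,n]$ bad if $\Psi_s\notin\mathcal K\setminus E$. By \eqref{e:count}, a regular path has at most $1+32\e n+2\e n\le35\e n$ bad times. So some residue class modulo $\ell$ contains at most $35\e n/\ell$ of them. This class cuts $[0,n]$ into blocks of length $\ell$ and two end pieces. The blocks with no bad endpoint cover all but at most $70\e n+2\ell$ steps.

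There are at most $\ell2^{n/\ell}$ choices of the residue class and of this set of blocks. Fix one choice. By \eqref{e:n2}, the operator $h\mapsto1_{\mathcal K\setminus E}\,\mathcal L_\tau^\ell(1_{\mathcal K}h)$, which corresponds to one chosen block, has norm at most $2H$ on bounded functions. By Lemma~\ref{l:transfer}, each remaining step has norm at most $e^{\kappa\lambda Q^2}$. Hence the density of $\Psi_n$ on the regular paths is at most
\[
H_0\,\ell\,(4H)^{n/\ell}\,e^{\kappa\lambda Q^2(70\e n+2\ell)}\le CH_0e^{0.57\lambda n}.\qedhere
\]
\end{proof}

\subsubsection*{The smoothing estimate}

For $n\in\NN$ put
\[
\delta=e^{-\lambda n},\qquad r=\delta^{4\kappa},\qquad t=\lceil n^{1/10}\rceil,\qquad \beta_n(y)=\PP_y\Big(\max_{s\le n}Y_s\ge t-1\Big).
\]
For $s\le n$, the map $\g_{s,1}$ has Lipschitz constant at most $\delta^{-\kappa}=r^{-1/4}$. The functions $f^\#$ with $f\in\mathcal G$ are uniformly Lipschitz, and $\delta=o(e^{-t})$. Hence, for large $n$,
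\begin{equation}\label{e:beta}
\PP_x\Big(\max_{s\le n}Y_s\ge t\Big)\le\beta_n(y)\qquad\text{if }d(x,y)\le r .
\end{equation}

\begin{prop}\label{p:smooth}
Let $n$ be large and assume $(R_t)$. For every Borel function $F:\CCI\to[0,1]$ there is a Borel set $Z$ with $m(Z)\le e^{-\sqrt n}$ such that
\[
S_r(M^nF)\le M^n(S_{r^2}F)+2\beta_n+3/n\qquad\text{outside }Z.
\]
\end{prop}

\begin{proof}
{\em Step 1: reduction to an oscillating function.}
Let $\varphi=F^{[r^2]}$, as in \eqref{e:maj}. Let $\Delta_S=(1+|z|^2)^2\Delta$ be the spherical Laplacian. Put $\varphi_0=e^{r\Delta_S}\varphi$ and $\psi=\varphi-\varphi_0$. The gradient estimate for the heat kernel gives $\Lip\varphi_0\le Cr^{-1/2}$. So $|\psi|\le1$ and $\Lip\psi\le2r^{-2}$. Moreover $\psi=\Delta_S\Theta$, where $\Theta=-\int_0^re^{s\Delta_S}\varphi\,ds$ satisfies $|\Theta|\le r$. Define
\[
Z=\{y\mid S_r|M^n\psi|(y)>\beta_n(y)+1/n\}.
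\]
We have $\Lip M^n\varphi_0\le Cr^{-3/4}$. So for $y\notin Z$ and $x\in B(y,r)$,
\[
M^nF(x)\le M^n\varphi(x)\le M^n\varphi(y)+Cr^{1/4}+2\beta_n(y)+2/n .
\]
This gives the required inequality outside $Z$. We suppose that $m(Z)>e^{-\sqrt n}$ and derive a contradiction.

\smallskip
{\em Step 2: localization.}
Put $\rho=\delta^{1+\alpha}$ and $K=e^{2\sqrt n}$. By Fubini's theorem there is a ball $B'$ of radius $\rho/4$ with $m(Z\cap B')\ge e^{-\sqrt n}m(B')$. Let $m'$ be the normalized restriction of $m$ to $Z\cap B'$. Choose $b\in Z\cap B'$ with $\beta_n(b)\le\int\beta_n\,dm'$, and a rotation $U_b$ with $U_b(0)=b$.

For $y\in Z\cap B'$ choose $y^*\in B(y,r)$ with $|M^n\psi(y^*)|>\beta_n(y)+1/n$. Since $M^n\psi$ is continuous, this can be done measurably, with values in a countable dense set. Let $\nu$ be the image of the signed measure $\operatorname{sign}(M^n\psi(y^*))\,dm'(y)$ under $y\mapsto U_b^{-1}(y^*)/\rho$. It is supported in $\DD$, and
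\[
|\nu|(D(u,s))\le Ce^{\sqrt n}(s+r/\rho)^2\le Ks^2\qquad(s\ge r^{1/8}).
\]
The random variable $X=\int\psi(\g_{n,1}(U_b(\rho u)))\,d\nu(u)$ satisfies
\begin{equation}\label{e:X}
|X|\le1,\qquad \EE X>\beta_n(b)+1/n .
\end{equation}

\smallskip
{\em Step 3: replacing the composition by a jet.}
Put $N=16\kappa$. Choose $\Psi_0=(U,a)$ independently of $\g$, uniformly subject to the following conditions: $U$ is within $\delta^N$ of $U_b$, $|a_i|\le\delta^N$ for $i\le N$, and $|a_i|\le1$ for $i>N$. This jet is admissible, and its density is at most
\[
H_0=C\delta^{-3N-2N(N-1)}\le C\delta^{-768\kappa^2}.
\]
Note that this exponent does not involve $Q$. For $u\in\DD$ we have $d(\Psi_0(\rho u),U_b(\rho u))\le C\delta^N$. After applying $\g_{n,1}$, this distance is at most $C\delta^{15\kappa}\le r^3$. By \eqref{e:irreg} and \eqref{e:beta},
\begin{equation}\label{e:irreg2}
\PP(\text{the path is not $n$-regular})\le\beta_n(b)+o(1/n).
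\end{equation}

Consider a regular path. Then $\varrho_n\ge R:=c_0\delta^{8\e}$, and $\sigma_0=\rho\,\g_{n,1}^\#(z_0)$ lies in the interval $[\delta^{\alpha+4\e},\delta^{\alpha-4\e}]$. Let $\Sigma$ be an $r^3$-dense subset of this interval with at most $r^{-3}$ elements. By Lemma~\ref{l:koebe}(2), the coefficient vector of $\Psi_n$ lies in
\[
\mathcal B=\{a\mid|a_i|\le(4/R)^i\text{ for }2\le i\le Q\},
\]
and for $u\in\DD$,
\[
d\big(\g_{n,1}(\Psi_0(\rho u)),\Psi_n(\sigma_0u)\big)\le C\delta^{(\alpha-12\e)Q}\le r^3 .
\]
For $a\in\mathcal B$ we have $|P_a'|\le2$ on $D(0,\delta^{\alpha-4\e})$. Since $\Lip\psi\le2r^{-2}$, there is $\sigma\in\Sigma$ with
\begin{equation}\label{e:approx}
\Big|X-\int\psi(\Psi_n(\sigma u))\,d\nu(u)\Big|\le Cr .
\end{equation}

\smallskip
{\em Step 4: the exceptional jets.}
Let $\mathcal E$ be the set of $\Psi\in\Rot\times\mathcal B$ such that $|\int\psi(\Psi(\sigma u))\,d\nu(u)|\ge1/K$ for some $\sigma\in\Sigma$. Fix $U\in\Rot$ and $\sigma\in\Sigma$, and let $\mathcal E_{U,\sigma}\subset\mathcal B$ be the corresponding set of coefficient vectors.

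With $\xi$ as in Lemma~\ref{l:poly}, put $a_i^\xi=r^{1/4}\sigma^{-i}\xi_i$ for $2\le i\le2q+1$, and $a_i^\xi=0$ for larger $i$. Then $|a_i^\xi|\le1$, because $(2q+1)(\alpha+4\e)\le\kappa$. By translation invariance,
\[
\Leb(\mathcal E_{U,\sigma})=\int_{2\mathcal B}\PP(a+a^\xi\in\mathcal E_{U,\sigma})\,da .
\]
For $a\in2\mathcal B$, the map $P(u)=P_a(\sigma u)$ sends $\DD$ into itself, and $P_{a+a^\xi}(\sigma u)=P^\xi(u)$. So Lemma~\ref{l:poly}, applied to $\psi\circ U$, bounds the integrand by $CK^Cr^{q/4}$. Also $\Leb(2\mathcal B)\le C\delta^{-16\e Q^2}\le C\delta^{-1}$. Hence
\[
\vol\mathcal E\le CK^C\delta^{-1}r^{-3}r^{q/4}=CK^C\delta^{4000\kappa^2-12\kappa-1}.
\]
By Lemma~\ref{l:density}, the probability that the path is regular and $\Psi_n\in\mathcal E$ is at most
\[
CK^C\delta^{4000\kappa^2-768\kappa^2-12\kappa-2}\le\delta .
\]
On all other regular paths, \eqref{e:approx} gives $|X|\le1/K+Cr$. With \eqref{e:irreg2} we obtain $\EE X\le\beta_n(b)+o(1/n)$. This contradicts \eqref{e:X}.
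\end{proof}

\subsubsection*{Induction on scales}

Let $n_0$ be a large integer. For $i\ge0$ put
\[
n_i=2^in_0,\quad s_i=n_i-n_0,\quad t_i=\lceil n_i^{1/10}\rceil,\quad r_i=e^{-4\kappa\lambda n_i},\quad m_i=(M^*)^{s_i}m .
\]
Then $s_{i+1}=s_i+n_i\le t_i^{11}$, $r_{i+1}=r_i^2$ and $m_0=m$.

Assume $(R_{t_i})$. Since $Y_s\ge t_i-1$ implies $V_s\ge t_i$, Lemma~\ref{l:leb} gives
\begin{equation}\label{e:step1}
\int\beta_{n_i}\,dm_i\le1/t_i .
\end{equation}
By Lemmas~\ref{l:leb} and \ref{l:koebe}(1), the set $Z$ of Proposition~\ref{p:smooth} has $m_i(Z)\le1/t_i+Ce^{2t_i-\sqrt{n_i}}$. So for every Borel function $F:\CCI\to[0,1]$,
\begin{equation}\label{e:step2}
\int S_{r_i}(M^{n_i}F)\,dm_i\le\int S_{r_{i+1}}F\,dm_{i+1}+4/t_i .
\end{equation}

We fix $n_0$ so large that $t_0\ge T$, that these implications hold for all $i\ge0$, and that
\begin{equation}\label{e:sum}
\sum_{i\ge0}5/t_i\le\eta/(3C_0).
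\end{equation}
Then we shrink $\Omega$ for the last time. By \eqref{e:base} and semicontinuity, we may assume that
\begin{gather}
\sup_z\PP_z\Big(\max_{s\le u^4}Y_s\ge u\Big)\le\eta/3\qquad(T\le u\le n_0),\label{e:n4}\\
\|M\varphi-M_{\tau_0}\varphi\|_\infty\le\eta/3\qquad\text{whenever }\Lip\varphi\le1/r_0 .\label{e:n5}
\end{gather}
By \eqref{e:maj} and \eqref{e:n5}, every Borel function $F:\CCI\to[0,1]$ satisfies
\begin{equation}\label{e:first}
MF\le M_{\tau_0}(S_{r_0}F)+\eta/3 .
\end{equation}

\begin{lem}\label{l:ind}
For every $\tau\in\Omega$, the condition $(R_t)$ holds for all $t\ge T$.
\end{lem}

\begin{proof}
By \eqref{e:n4} it holds for $t\le n_0$. Let $t>n_0$ and assume $(R_{t-1})$. Let $j$ be the least index with $s_j\ge t^4$. For $i<j$ we have $n_i<t^4+t$, and so $t_i\le t-1$. Thus \eqref{e:step1} and \eqref{e:step2} hold for $i<j$.

Put $F_i(z)=\PP_z(Y_s\ge t\text{ for some }s\le s_j-s_i)$, so that $F_j=0$. By the Markov property and \eqref{e:beta},
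\[
S_{r_i}F_i\le\beta_{n_i}+S_{r_i}(M^{n_i}F_{i+1})\qquad(i<j).
\]
We integrate against $m_i$ and sum over $i$. By \eqref{e:step1}--\eqref{e:sum}, this gives $\int S_{r_0}F_0\,dm\le\eta/(3C_0)$. Hence $MF_0\le2\eta/3$, by \eqref{e:first} and (H3). Finally, \eqref{e:n4} gives
\[
\PP_z\Big(\max_{s\le t^4}Y_s\ge t\Big)\le\PP_z(Y_1\ge t)+MF_0(z)\le\eta .\qedhere
\]
\end{proof}

\subsubsection*{End of the proof of Theorem~\ref{t:pos}}

By Lemma~\ref{l:ind}, \eqref{e:step2} holds for all $i$. Let $\Lip\varphi\le1$, and put $\omega_k=\osc M^k\varphi$. Given $k\ge n_0$, choose $j$ with $k\le n_j<2k$. Put $F=M^k\varphi$ and $\widetilde F=M^{s_j}F$. Then $r_j\Lip F\le e^{-k}$. We apply \eqref{e:step2} for $i=0,\dots,j-1$, after normalizing $F$ to take values in $[0,1]$. This gives
\[
\int S_{r_0}\widetilde F\,dm\le\int S_{r_j}F\,dm_j+\frac{\eta\omega_k}{3C_0}
\le\int\widetilde F\,dm+e^{-k}+\frac{\eta\omega_k}{3C_0}.
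\]
Since $S_{r_0}\widetilde F-\widetilde F\ge0$, it follows from \eqref{e:first} and (H3) that
\[
M\widetilde F\le M_{\tau_0}\widetilde F+\eta\omega_k+C_0e^{-k}.
\]
The same holds for $-\varphi$. We have $k+s_j+1\le3k$, so (H3) yields
\[
\omega_{3k}\le\osc M\widetilde F\le(3^{-p-2}+2\eta)\omega_k+2C_0e^{-k}\le3^{-p-1}\omega_k+2C_0e^{-k}.
\]
As $\omega_k$ is non-increasing, $\omega_k\le Ck^{-p}$. By \eqref{e:osc}, this proves the uniqueness of $\mu_\tau$ and the rate of convergence.

Next we prove absolute continuity. Take $n=t^4$ with $t$ large. By Lemma~\ref{l:LD} and \eqref{e:count}, with $\PP_m$-probability at least $1/2$ we have $V_s=0$ for at least half of the times $s\le n$. So by Lemma~\ref{l:koebe}(1), the measure $\frac1n\sum_{s=1}^n(M^*)^sm$ dominates a measure of mass at least $1/4$ and density at most $C$. Letting $n\to\infty$, we see that the absolutely continuous part $\mu_{ac}$ of $\mu_\tau$ is non-zero. The measure $M^*\mu_{ac}$ is absolutely continuous and at most $\mu_\tau$. So it is at most $\mu_{ac}$, and equality follows by comparing masses. By uniqueness, $\mu_\tau=\mu_{ac}$.

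Finally, integrate the first inequality of Lemma~\ref{l:LD} against $\mu_\tau$ and let $t\to\infty$. We get $\int\EE_zY_1\,d\mu_\tau(z)\le3\e\lambda$, and hence $\chi(\tau)\ge(1-3\e)\lambda>0$. The unique stationary measure is ergodic. So for almost every $\g$ we have $\g_{n,1}^\#(z)\to\infty$ at $\mu_\tau$-almost every $z$, and $J_\g$ contains the support of $\mu_\tau$. This support is invariant under the original semigroup, so it is $\CCI$ by Theorem~\ref{t:persist}(1). \qed

\subsection{Proof of Theorem~\ref{t:main}}

For each smooth minimal $\tau_0\in\Mc(\mathcal Y)$ with $\chi(\tau_0)\ne0$, choose an open neighborhood in $\Mc(\mathcal Y)$ on which Theorem~\ref{t:persist}(1) applies, together with Theorem~\ref{t:neg} or Theorem~\ref{t:pos}. Let $\mathcal V_-$ and $\mathcal V_+$ be the unions of these neighborhoods, according to the sign of $\chi(\tau_0)$. The set $\mathcal V_0$ is open by Theorem~\ref{t:sumi}(1). The three sets are disjoint, because mean stable systems have non-empty Fatou sets and the exponents on $\mathcal V_-$ and $\mathcal V_+$ have opposite signs.

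Statement (4) holds by construction. In (3), full support follows from minimality. Continuity follows from uniqueness, since limits of stationary measures are stationary.

Let $\tau\in\mathcal V_-\cup\mathcal V_+$. Lipschitz functions are dense in $C(\CCI)$, so $M_\tau^n\varphi\to\int\varphi\,d\mu_\tau$ uniformly for every continuous $\varphi$. This gives the required decomposition, with $U_\tau$ the space of constants. It also shows that the continuous maps $(M_\tau^*)^n$ converge uniformly to a constant map, so they are equicontinuous. Together with Theorem~\ref{t:sumi}(1), this proves (2).

It remains to prove density. Let $\mathcal W\subset\Mc(\mathcal Y)$ be a non-empty open set disjoint from $\mathcal V_0$. Finitely supported measures are dense, so we can choose one, $\tau_1\in\mathcal W$. Put
\[
\mathcal Y'=\{A\circ f\mid A\in\Aut,\ f\in\G_{\tau_1}\}\subset\mathcal Y .
\]
This set is closed: if $A_n\circ f$ converges uniformly, then so does $A_n$, because $f$ is onto. It satisfies the other hypothesis of Theorem~\ref{t:alt} as well. By the choice of $\mathcal W$, the second alternative of that theorem holds for $\tau_1$.

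Let $\tau_0$ be the law of $A\circ f\circ B$, where $A,f,B$ are independent and $f$ has law $\tau_1$. Here $A$ and $B$ have a smooth density which is positive at the identity and supported close to it. Then $\tau_0$ is smooth and belongs to $\mathcal W$. Its support contains a compact neighborhood of $\G_{\tau_1}$ in $\mathcal Y'$, so $\tau_0$ is minimal. By Theorem~\ref{t:persist}(2), $\mathcal W$ meets $\mathcal V_-\cup\mathcal V_+$. Hence $\mathcal V$ is dense. Since it is also open, its finitely supported elements are dense. \qed

\section{Examples}\label{Examples}

\begin{ex}\label{ex:quad}
Let $\mathcal Y$ be the space of quadratic rational maps. Then $\mathcal V_0\ne\emptyset$, by Theorem~\ref{t:sumi}(2). We show that $\mathcal V_-$ and $\mathcal V_+$ are non-empty too.

For $a>0$ let $f_a(z)=az^2$. Under $m$, the variable $s=|z|^2$ has density $(1+s)^{-2}$. Hence
\[
I(a):=\int\log f_a^\#\,dm=\log(2a)+1-\int_0^\infty\frac{\log(1+a^2s^2)}{(1+s)^2}\,ds .
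\]
This gives $I(1)=1+\log2-\pi/2>0$ and $I(6)\le1-\log3<0$.

Let $A,B$ be independent, with a smooth density on $\Aut$ which is invariant under left and right multiplication by $\Rot$ and is supported close to $\Rot$. Let $\tau_a$ be the law of $A\circ f_a\circ B$. For every $z$, the points $A(z)$ and $B(z)$ have law $m$. So $\tau_a$ is smooth and minimal, and $\mu_{\tau_a}=m$. Since $\log A^\#$ and $\log B^\#$ are uniformly small, $\chi(\tau_a)$ is close to $I(a)$. Thus $\tau_1\in\mathcal V_+$ and $\tau_6\in\mathcal V_-$. By Theorem~\ref{t:persist}(1), mean stable systems are not dense in $\Mc(\Ratp)$.
\end{ex}

\begin{ex}
Choose a finitely supported measure $\sum_{j=1}^kp_j\delta_{h_j}$ close to the measure $\tau_1$ of Example~\ref{ex:quad}. Then Theorem~\ref{t:pos} applies to all $k$-tuples of quadratic rational maps near $(h_1,\dots,h_k)$, with all weights near $(p_1,\dots,p_k)$. For each of these systems, almost every sequence of maps has Julia set $\CCI$. Nevertheless, from every initial point, the finitely supported distributions of $z_n$ converge to one absolutely continuous measure of full support.
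\end{ex}

\end{document}
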